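\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}

\begin{document}

\title[Characters and the skein module to all orders]{Rings of $SL_2(\bC)$-Characters and the Kauffman Bracket Skein Module to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

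\begin{abstract}
At $A=-1$ the Kauffman bracket skein module of a compact orientable 3-manifold $M$ is the ring of functions on its scheme of $SL_2(\bC)$ characters. We show that this isomorphism persists to all orders in $A+1$ whenever the character variety of $M$ has at most half the dimension of that of $\partial M$. For closed manifolds the condition is also necessary. The proof lifts relations among traces to pairs of commuting handle slides. It also shows that the generic skein module of a closed manifold has dimension at least the number of isolated characters, counted with multiplicity. Finally we prove that the generic skein module is never zero.
\par\smallskip\noindent{\em Keywords: skein module, character variety, deformation, torsion, 3-manifold.}
\par\smallskip\noindent{\em Mathematics Subject Classification:} 57K31.
\end{abstract}

\maketitle

\section{Introduction}

Bullock \cite{B} proved that the Kauffman bracket skein module $K(M)$, specialized at $A=-1$ and divided by its nilradical, is the coordinate ring of the $SL_2(\bC)$ character variety $X(M)$. Przytycki and Sikora \cite{PS} accounted for the nilradical: the specialization itself is the ring $\cC(M)$ of the character scheme. Nilpotents do occur \cite{KM}, even for small Seifert manifolds \cite{D}.

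These theorems are often summarized by calling $K(M)$ a deformation of $\cC(M)$. They concern only one value of $A$, however, and a nonzero function on $X(M)$ may well be represented by a torsion skein. Our main result (Theorem \ref{main}) gives a condition under which the whole ring deforms. If $\dim X(M)\le\frac12\dim X(\partial M)$, then Bullock's map lifts to an isomorphism
\[\varprojlim K(M)/(A+1)^nK(M)\;\cong\;\cC(M)[[A+1]].\]
Nothing is assumed about nilpotents, reducible characters or finite generation. For closed $M$ the result is sharp: the lift exists if and only if $X(M)$ is finite, and if and only if $K(M)$ has no $(A+1)$-torsion. We also obtain two results at generic $A$. The rank of $K(M)$, for closed $M$, is at least the number of isolated characters counted with multiplicity (Theorem \ref{rank}). For every compact $M$ it is at least one (Theorem \ref{nonzero}).

Earlier deformation results came from computations in particular families, such as two-bridge knots \cite{Le} and torus knots \cite{Ma}. Belletti and Detcherry \cite{BD1} showed that a closed manifold with infinite $X(M)$ has $(A+1)$-torsion; we supply the converse. Detcherry, Kalfagianni and Sikora \cite{DKS} proved $|X(M)|\le\rk K(M)\le\dim\cC(M)$ for closed $M$, assuming that $K(M)$ is {\em tame}, which requires it to be a direct sum of cyclic modules. Under the same assumption Farajzadeh-Tehrani, Frohman and Kania-Bartoszy\'nska \cite{FFK} obtained $\rk K(M)=\dim\cC(M)$ for homology spheres; see also \cite{Ko}. Our lower bound needs neither hypothesis. That the rank is always positive was conjectured in \cite{DKS} and proved there for rational homology spheres. Our bound agrees with the conjectural description of skein modules by vanishing cycles \cite{GJS,GS}, whose analog for smooth symplectic varieties is proved in \cite{GS}.

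Section 2 collects the known results that we use. In Section 3 a Heegaard splitting reduces the problem to the vanishing of a module $\cT$ defined by representation schemes alone. Section 4 proves the vanishing and deduces the main theorem. The difficulty there lies at the reducible characters, where the character variety of the Heegaard surface is singular. Section 5, which is independent of the previous two, treats positivity of the rank.

\section{Definitions and Background}

All 3-manifolds are compact, connected and oriented. We cap off boundary spheres, since this changes neither the skein module nor the fundamental group. Let $t$ be the number of tori in $\partial M$ and put
\[e=e(M)=t+\sum_S\bigl(3\,\mathrm{genus}(S)-3\bigr),\]
summed over the components of $\partial M$. This is half the dimension of the character variety of $\partial M$.

Let $R=\bC[A^{\pm1}]$ and $h=A+1$. The $R$-module $K(M)$ is generated by isotopy classes of framed links, subject to the Kauffman relations $L=AL_0+A^{-1}L_\infty$ and $L\amalg\bigcirc=-(A^2+A^{-2})L$. We write
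\[V(M)=K(M)/hK(M),\qquad \widehat K(M)=\varprojlim K(M)/h^nK(M),\]
and $\rk K(M)$ for the dimension of $K(M)\otimes_R\bC(A)$.

Suppose an $R$-module $Y$ has no $h$-torsion. Elements that are independent over $\bC$ in $Y/hY$ are then independent over $R$, since a relation can be divided by $h$. Likewise, lifts of a basis of $Y/hY$ form a basis of each $Y/h^nY$ over $R/(h^n)$. Hence the completion of $Y$ is isomorphic to $(Y/hY)[[h]]$.

Let $G=SL_2(\bC)$. For a finitely generated group $\pi$, let $\cO(\pi)$ be the coordinate ring of the scheme $\mathrm{Hom}(\pi,G)$. Put $\cC(M)=\cO(\pi_1M)^G$. Its maximal ideals are the points of $X(M)$.

\begin{theorem}\label{BPS}{\rm (Bullock \cite{B}, Przytycki--Sikora \cite{PS})}
Sending each knot to minus its trace function defines an isomorphism of algebras $\Phi:V(M)\to\cC(M)$.
\end{theorem}

\begin{theorem}\label{handles}{\rm (Hoste--Przytycki, Przytycki; see \cite{Pr})}
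For a compact oriented surface $F$ the module $K(F\times I)$ is free. In particular the module of a handlebody is free. Attaching 3-handles does not change a skein module. Attaching 2-handles induces a surjection whose kernel is spanned by differences of links related by a slide over one of the handles.
\end{theorem}

\begin{theorem}\label{finite}{\rm (Gunningham--Jordan--Safronov \cite{GJS})}
If $M$ is closed then $\rk K(M)$ is finite.
\end{theorem}

Let $\fg=\mathfrak{sl}_2(\bC)$. Say that a finite dimensional $G$-module has {\em spin at most $s$} if it is a sum of irreducibles of odd dimension at most $2s+1$. Thus $\fg$ has spin one, and bounds on spin add under tensor products.

\begin{theorem}\label{vdb}{\rm (Van den Bergh \cite{VdB})}
If $g\ge3$ and $U$ has spin at most $g-2$, then $(\bC[\fg^g]\otimes U)^G$ is a maximal Cohen--Macaulay module over $\bC[\fg^g]^G$, a domain of dimension $3g-3$.
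\end{theorem}

We need a few elementary facts about $G$. Taking the traceless part of a matrix is an equivariant map $G\to\fg$, and $\bC[G]$ is free over $\bC[\fg]$ with invariant basis $\{1,\tr\}$. The centralizer of a nonzero $\xi\in\fg$ is
\[G_\xi=\{s+\lambda\xi\mid s^2+\lambda^2\det\xi=1\}.\]
These form a smooth family of commutative one dimensional groups over $\fg\setminus0$.

Identify $\fg$ with $\bC^3$ so that the dot and cross products are equivariant. Two matrices commute exactly when their traceless parts satisfy $x\times y=0$. By the Hilbert--Burch theorem and flat base change, $\cO(\bZ^2)$ has the resolution
\begin{equation}\label{HB}
0\to\bC[G^2]^{\oplus2}\xrightarrow{(p,q)\mapsto px+qy}\bC[G^2]\otimes\fg\xrightarrow{v\mapsto v\cdot(x\times y)}\bC[G^2].
\end{equation}
So the scheme of commuting pairs is Cohen--Macaulay of dimension four. Where one of the matrices is noncentral, projection to that matrix is smooth, with fibers $G_\xi$. It follows that the scheme is reduced and that diagonalizable pairs are dense in it.

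\section{Handle Slides}

Fix a Heegaard surface $\Sigma$ in $M$ of genus $g\ge3$. On one side is a handlebody $H$. On the other is a compression body $C$, which is a boundary connected sum of solid tori and of products $S\times I$, one for each component $S$ of $\partial M$. Correspondingly $\Sigma$ is a connected sum. Delete a disk $\Delta$ from each summand $S$ of genus at least two, and call the resulting surface $F$.

Now $M$ is built from $F\times I$ with two families of 2- and 3-handles. The first consists of the handles of $C$. The second consists of the plugs $\Delta\times I$ and the handles of $H$. Let $M_i$ be the result of attaching only the $i$-th family. Then $M_2\cong H$, and $M_1$ is a boundary connected sum of a handlebody and $t$ copies of $T^2\times I$.

We use a free group $\Gamma$ mapping onto $\pi_1F$, with a basis that includes elements $a_1,\dots,a_t,b_1,\dots,b_k$, such that $\pi_1M_1$ is obtained by imposing
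\begin{equation}\label{rel}
[a_i,b_i]=1\quad(i\le t),\qquad b_i=1\quad(t<i\le k).
\end{equation}

{\em Case 1: $F\ne\Sigma$.} Take $\Gamma=\pi_1F$ and single out one punctured summand. The first family may be taken to consist of $k$ 2-handles, attached along the meridians of the solid tori and along the curves splitting off the other summands $S$. A curve splitting off a torus is a commutator. A curve splitting off a punctured summand can replace the loop about that puncture in a free basis. This gives (\ref{rel}). The Euler characteristic $1-g+k$ of $M$ is half that of $\partial M$, so
\begin{equation}\label{count}
k\le g-2,\qquad 3k-t=3g-3-e.
\end{equation}

{\em Case 2: $F=\Sigma$.} Take $\Gamma$ to be the group of $\Sigma$ less a disk, with standard generators $a_1,b_1,\dots,a_g,b_g$. Here $k=g$ and $e=t$, and $\pi_1F$ has the single relator $c=\prod[a_i,b_i]$.

\smallskip
Let $\cA=K(F\times I)$ and let $I_i$ be the kernel of $\cA\to K(M_i)$. By Theorem \ref{handles}, the modules $\cA$ and $\cA/I_2$ are free and $K(M)=\cA/(I_1+I_2)$.

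\begin{lemma}\label{sat}
There is a submodule $I_1'\supset I_1$ such that $\cA/I_1'$ is torsion free and $I_1'\subset I_1+h^n\cA$ for all $n$. If $t=0$ then $I_1'=I_1$.
\end{lemma}

\begin{proof}
Every Dehn filling $M_1'$ of the $t$ tori of $M_1$ is a handlebody. Let $I_1'$ be the intersection of the kernels of all the maps $\cA\to K(M_1')$. Then $\cA/I_1'$ embeds in a product of free modules.

The ring $\cO(\pi_1M_1)$ is reduced. Representations that extend over some filling are Zariski dense, because the one dimensional subtori of $(\bC^*)^2$ have dense union. By Theorem \ref{BPS}, $I_1'$ therefore maps to zero in $V(M_1)=\cA/(I_1+h\cA)$. Since $\cA/I_1'$ is torsion free, $I_1'=I_1+hI_1'$. Now iterate.
\end{proof}

Let $B=\cO(\Gamma)$, and let $J_0$, $J_1$ and $J_2$ be the kernels of the maps from $B$ to $\cO(\pi_1F)$, $\cO(\pi_1M_1)$ and $\cO(\pi_1M_2)$. Taking $G$-invariants is exact. So $\Phi$ maps $\cA$ onto $(B/J_0)^G$ with kernel $h\cA$, and it maps $I_i$ onto $(J_i/J_0)^G$. Define
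\[\cT=(J_1\cap J_2)^G\big/(J_1J_2+J_0)^G.\]
This is a module over $(B/(J_1+J_2))^G=\cC(M)$.

\begin{lemma}\label{slide}
$\Phi(I_1\cap I_2)$ contains $((J_1J_2+J_0)/J_0)^G$.
\end{lemma}

\begin{proof}
Modulo $J_0$, an element of $J_1J_2$ is a sum of terms $p(\rho;\rho(\alpha)-1,\rho(\beta)-1)$. Here $\alpha$ and $\beta$ are attaching curves from the first and second families, and $p(\rho;X,Y)$ is polynomial in the matrices of the generators and bilinear in the matrices $X$ and $Y$. For an invariant element we may average and take each $p$ invariant. Invariants of matrices are generated by traces of words \cite{Pro}, so it suffices to treat a product $p$ of such traces in which $X$ and $Y$ each occur once.

Choose a framed link $L$ in $F\times I$ with $\Phi(L)=\pm p(\rho;1,1)$, and mark the two points of $L$ corresponding to $X$ and $Y$. Join them by disjoint bands to copies of $\alpha$ and $\beta$, in such a way that the band sums insert $\alpha$ for $X$ and $\beta$ for $Y$. Let $L_\alpha$, $L_\beta$ and $L_{\alpha\beta}$ result from one or both of the corresponding handle slides. The element
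\[(L_{\alpha\beta}-L_\beta)-(L_\alpha-L)=(L_{\alpha\beta}-L_\alpha)-(L_\beta-L)\]
lies in $I_1\cap I_2$. By bilinearity its image is $\pm p(\rho;\rho(\alpha)-1,\rho(\beta)-1)$.
\end{proof}

\begin{prop}\label{divide}\mbox{}
\begin{enumerate}
\item If $\cT=0$ then $\cA/(I_1'+I_2)$ has no $h$-torsion.
\item Suppose $M$ is closed and $\cC(M)=\cC_0\times\cC_1$ with $\cC_0\cT=0$. Then $K(M)\to\cC_0$ factors through a quotient of $K(M)$ with no $h$-torsion.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $hx=x_1+x_2$ with $x_1\in I_1'$ and $x_2\in I_2$. Then $\Phi(x_1)=-\Phi(x_2)$ lies in $((J_1\cap J_2)/J_0)^G$. By Lemma \ref{slide} it equals $\Phi(z)$ for some $z\in I_1\cap I_2$. Thus $x_1-z=hx_1'$ and $x_2+z=hx_2'$. Since $\cA$, $\cA/I_1'$ and $\cA/I_2$ are torsion free, we get $x=x_1'+x_2'$ with $x_1'\in I_1'$ and $x_2'\in I_2$.

(2) Stacking makes $\cA$ an algebra, commutative modulo $h$. Order the product so that $I_1$ is a right ideal and $I_2$ a left ideal, and write $I_{12}=I_1+I_2$. Choose $s\in\cA$ mapping to $(0,1)\in\cC_0\times\cC_1$, and put $\cA_n=\sum_{j=0}^nh^js^{n-j}\cA$. For any $y\in\cA$,
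\[ys^n=\sum_j\binom nj s^{n-j}(-\operatorname{ad}s)^j(y),\qquad\text{so}\qquad[y,s^n]\in h\cA_{n-1}.\]
The submodule $\bigcap_n(I_{12}+\cA_n)$ contains $I_{12}$ and maps to zero in $\cC_0$. It is therefore enough to show that $hx\in I_{12}+\cA_n$ implies $x\in I_{12}+\cA_{n-2}$.

We have $hx\in I_{12}+s^ny+h\cA_{n-1}$ for some $y$. Then $s^ny$ vanishes in $\cC(M)$, and hence so does $sy$. Write $sy=y_1+y_2+hy'$ with $y_i\in I_i$. This gives
\[s^ny=y_1s^{n-1}+s^{n-1}y_2+[s^{n-1},y_1]+hs^{n-1}y'\in I_{12}+h\cA_{n-2}.\]
After changing $x$ by an element of $\cA_{n-2}$ we may thus assume $hx=x_1+x_2$ with $x_i\in I_i$. Since $1-s^n$ annihilates $\cT$, Lemma \ref{slide} provides $z\in I_1\cap I_2$ with $\Phi(z)=\Phi(x_1-x_1s^n)$. As in (1),
\[x_1=x_1s^n+z+hx_1',\qquad x_2=s^nx_2-z+hx_2',\qquad x_i'\in I_i.\]
Adding these gives $hx=[x_1,s^n]+hs^nx+h(x_1'+x_2')$, and we divide by $h$.
\end{proof}

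\section{The Completed Module}

Fix $\chi\in X(M)$ such that every component through $\chi$ has dimension at most $e$. We will show that $\cT$ vanishes near $\chi$. Choose an element of $B^G$ that is nonzero at $\chi$ and vanishes on the components of $X(M)$ of dimension greater than $e$. Multiply it by $2+\tr b_i$ for $t<i\le k$ and, in Case 2, by $2+\tr c$. Until the end of the proof of Proposition \ref{vanish} this function is inverted, without change of notation. The equations $b_i=1$ and $c=1$ are then equivalent, scheme theoretically, to the vanishing of the traceless parts.

Let $P=B/J_2$, a localization of $\bC[G^g]$, and let $\fa$ be the kernel of $P^G\to\cC(M)$. We write $H^j_\fa$ for local cohomology.

\begin{lemma}\label{depth}
For a finite dimensional $G$-module $U$ we have $H^j_\fa((P\otimes U)^G)=0$ when $j<2g-1-e$. If $U$ has spin at most $g-2$, the same holds when $j<3g-3-e$.
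\end{lemma}

\begin{proof}
The fibers of $G^g\to G^g/\!/G$ have dimension at most $g+1$. Indeed, the fiber of an irreducible character is one orbit, while a representation with a given reducible character is determined, up to finitely many choices, by an invariant line and $g$ off-diagonal entries. So $\fa P$ has height at least $2g-1-e$ in the regular ring $P$. The first claim follows, since $(P\otimes U)^G$ is a summand of $P\otimes U$ over $P^G$.

The ring $\bC[G^g]$ is free over $\bC[\fg^g]$ on a finite invariant basis. Under the second hypothesis, Theorem \ref{vdb} therefore makes $(P\otimes U)^G$ maximal Cohen--Macaulay over $P^G$. The height of $\fa$ is at least $3g-3-e$.
\end{proof}

We apply this through the usual acyclicity argument. Let $Y$ be a complex of $P^G$-modules that vanishes in high degrees, each of whose homology groups is killed by a power of $\fa$. Then $R\Gamma_\fa Y\simeq Y$, and the hypercohomology spectral sequence shows that
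\begin{equation}\label{acyc}
H^j_\fa(Y_{n+j})=0\ \text{ for all }j\ge0\quad\Longrightarrow\quad H_n(Y)=0.
\end{equation}

Let $x_i$ and $y_i$ be the traceless parts of $a_i$ and $b_i$. For $i\le t$ let $\cF^i$ be the complex (\ref{HB}) of $(x_i,y_i)$, extended to $B$. For $t<i\le k$ let $\cF^i=B\otimes\bigwedge\fg$ be the Koszul complex of $y_i$. Each $\cF^i$ is a graded commutative differential algebra. For $i\le t$ the product of two elements of degree one is defined by $\partial(vw)=(\partial v)w-(\partial w)v$, using exactness.

The tensor product $\cF$ of the $\cF^i$ is an equivariant free resolution of $B/J_1$, of length $N=3k-t$. Put $\cK=\cF\otimes_BP$. Its homology is killed by $\fa$, and
\[H_1(\cK)=\operatorname{Tor}_1^B(B/J_1,B/J_2)=(J_1\cap J_2)/J_1J_2.\]
Write $\cK_n=P\otimes U_n$. Every term of $\cF^i$ has spin at most one and the top term has spin zero, so
\begin{equation}\label{spin}
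U_{N-s}\text{ has spin at most }\min(s,k).
\end{equation}

In Case 2 we must also account for the relator $c$. The method is that of Eisenbud's operators \cite{E}, in the projective form of \cite{BW}. Let $S=\bC[\fg]$, with variable $\xi$, and set $W=\tr(\xi c)\in J_0\otimes S_1$. The three coefficients of $W$ generate $J_0$. Choose an invariant $\delta\in\cF_1\otimes S_1$ with $\partial\delta=W$, and let $D=\partial+\delta$, where $\delta$ acts by multiplication. Then $D^2=W$ on $\cF\otimes S$. So $D$ is a differential on $\cE=\cK\otimes S$, of degree $-1$ if $\cK_n\otimes S_j$ is given degree $n-2j$.

The local model for $\cE$ is the following. Given $n$-tuples $f$ and $u$ in a ring, let $\{f,u\}$ be the exterior algebra on $n$ generators, graded by parity, with the operator $\iota_f+u\wedge$. The square of this operator is $u\cdot f$. The module $\{f,u\}$ is the graded tensor product of the $\{f_i,u_i\}$, and it is contractible if some $f_i$ or $u_i$ is a unit.

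\begin{lemma}\label{spinor}
Let $Q$ be the local ring of a smooth point of a variety. Suppose that $f,u\in Q^n$ vanish at the point, that $u\cdot f=0$, and that the differentials $df_i,du_i$ span a space of dimension at least $n$ there. Then $Q/(f,u)$ is regular of codimension $n$. The homology of $\{f,u\}$ is one copy of $Q/(f,u)$, with the parity of $n-\rk df$.
\end{lemma}

\begin{proof}
After a linear change of basis, $df_1,\dots,df_r$ are independent and the other $df_i$ vanish. The quadratic term of $u\cdot f$ gives $\sum_{i\le r}du_i\,df_i=0$, so $du_1,\dots,du_r$ lie in the span of the $df_i$. Hence the entries of $u'=(f_1,\dots,f_r,u_{r+1},\dots,u_n)$ have independent differentials. Let $f'=(u_1,\dots,u_r,f_{r+1},\dots,f_n)$. Exchanging $f_i$ with $u_i$ reverses parity, so $\{f,u\}$ is $\{f',u'\}$ shifted by $r$.

Since $u'$ is a regular sequence and $u'\cdot f'=0$, we have $f'=\omega u'$ for a skew matrix $\omega$. The nilpotent operator $\theta=\frac12\sum\omega_{ij}\iota_i\iota_j$ satisfies $[\theta,u'\wedge]=\iota_{f'}$ and commutes with $\iota_{f'}$. So $\exp\theta$ conjugates $u'\wedge$ to $\iota_{f'}+u'\wedge$. The homology of $u'\wedge$ is $Q/(u')=Q/(f,u)$, in degree $n$.
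\end{proof}

\begin{lemma}\label{sheaf}
In Case 2, let $\cH$ be the homology sheaf of $(\cE,D)$ on $\Omega=\Spec P\times(\fg\setminus0)$. The odd part of $\cH$ is zero, and $H^1(\Omega,\cH)=0$.
\end{lemma}

\begin{proof}
A complex of finite length that is exact for $\partial$ is exact for $\partial+\delta$, since one can repeatedly remove the lowest term of a cycle. By taking cones, the same principle applies to quasi-isomorphisms. In particular $\cH$ vanishes at $p=(\rho,\xi)$ unless $\rho$ is a representation of $\pi_1M$, as we now assume.

{\em Step 1: The local form.} Work in the local ring of $\Spec B\times\fg$ at $p$, and write $\delta=\sum\delta_i$ with $\delta_i\in\cF^i_1$. Then $(\cF,D)$ is the tensor product of the factors $(\cF^i,\partial+\delta_i)$, whose operators have squares $W_i=\partial\delta_i$. For $i>t$ the factor is $\{y_i,\delta_i\}$. We replace each remaining factor by some $\{f,u\}$ on two generators, changing neither $W_i$ nor $\cH_p$.

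First treat those $i\le t$ for which $\rho(a_i)$ and $\rho(b_i)$ are not both central. The commuting scheme is smooth there, so its ideal is generated by a regular sequence $f=(\partial v_1,\partial v_2)$ with $v_j\in\cF^i_1$. Multiplication maps the Koszul complex of $f$ to $\cF^i$, and this is a homotopy equivalence of resolutions. By exactness $\delta_i=u_1v_1+u_2v_2+\partial s$ with $s\in\cF^i_2$. Conjugation by $1+s$ removes the term $\partial s$, so the factor may be replaced by $\{f,u\}$.

Now suppose both matrices are central. Vary only $a_i$ and $b_i$ in the identity $W=\sum W_j$ and compare quadratic terms. This shows that $\delta_i(p)$ is a nonzero multiple of $\xi$. Extend $v_0=\delta_i$ to a basis $v_0,v_1,v_2$ of $\cF^i_1$ with determinant one, and write $x_i=\sum x^jv_j$ and $y_i=\sum y^jv_j$. Then $W_i=x^1y^2-x^2y^1\ne0$. The span of $1$ and $v_0$ is invariant under $\partial+\delta_i$ and contractible, so we may divide it out. On the quotient, the map from the even part to the odd part has columns $(x^1,x^2)$ and $(y^1,y^2)$. The map back must be the adjugate. Thus the quotient is $\{(y^2,-y^1),(x^1,x^2)\}$.

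Altogether $\cH_p$ is the homology of $\{f,u\}\otimes_BP$, for $N$-tuples $f$ and $u$ with $u\cdot f=W$, where $N=3g-t$. The entries of $f$ include those of $y_i$ for $i>t$. If $\rho$ is noncentral on every boundary torus, then $f$ generates $J_1$ at $\rho$.

{\em Step 2: The support.} Suppose $\cH_p\neq0$. Then $f$ and $u$ vanish at $p$, and so does $dW$. Choose a second basis $a_i',b_i'$ of $\Gamma$ such that $c=\prod[a_i',b_i']$ and the $b_i'$ are meridians of $H$. If $\beta_i$ is the traceless part of $b_i'$, then near $\rho$
\[W\equiv\sum_i\tr\bigl((a_i'^{-1}\xi a_i'-\xi)\beta_i\bigr)\pmod{J_2^2}.\]
It follows that $\rho$ takes values in $G_\xi$. So $\cH$ is supported on
\[Z=\{(\rho,\xi)\in\Omega\mid\rho\in\mathrm{Hom}(H_1(M),G_\xi)\}.\]
We may assume $Z$ is nonempty. Every abelian character lies on a component of dimension at least $b_1(M)$, so $b_1(M)\le t$. By duality the kernel of $H_1(\partial M;\bQ)\to H_1(M;\bQ)$ is Lagrangian. Hence $b_1(M)=t$, and each boundary torus has infinite image in $H_1(M)$. The power maps of the groups $G_\xi$ are \'etale, so $Z$ is smooth over $\fg\setminus0$ of relative dimension $t$.

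Let $v$ be a tangent vector to $\Spec P$ at $\rho$, viewed as a cocycle on $\pi_1H$, with $df(v)=du(v)=0$. Then $v$ is in the kernel of the Hessian of $W(\cdot,\xi)$. The displayed congruence gives $[v(a_i'),\xi]=0$ for all $i$, so $v$ is a homomorphism $\pi_1H\to\bC\xi$. It kills commutators, and it kills $b_i$ for $i>t$ because $dy_i(v)=0$. It therefore factors through $H_1(M)$. Such $v$ form a space of dimension at most $t$, so $(df,du)$ has rank at least $N$ on $\Spec P$.

By Lemma \ref{spinor}, $\cH_p$ is the local ring of a smooth subvariety of dimension $t+3$, placed in a single parity. That subvariety lies in $Z$, and so agrees with $Z$ near $p$. On each component of $Z$, then, $\cH$ is either zero or a line bundle of constant parity.

{\em Step 3: The parity.} Each component of $Z$ is $G$-invariant and dominates $\fg$, so it contains points with $\xi$ diagonal. Unitary characters are Zariski dense in $\mathrm{Hom}(H_1(M),\bC^*)$. We may therefore compute the parity at a point where $\rho=\mathrm{diag}(\psi,\psi^{-1})$ is unitary and is noncentral on every boundary torus. There $f$ generates $J_1$, so $\rk df=3g-\dim Z^1(\pi_1M;\fg)$ and
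\[N-\rk df=\dim Z^1(\pi_1M;\bC_{\psi^2})+\dim Z^1(\pi_1M;\bC_{\psi^{-2}}).\]
These two spaces of cocycles are complex conjugate, so the parity is even.

{\em Step 4: The cohomology.} The grading makes $\cH$ equivariant for the scaling of $\xi$. Its direct image on $\bar Z=Z/\bC^*\subset\Spec P\times\bP^2$ is thus a direct sum of line bundles. Since $\Spec P$ is affine, it suffices to show that $R^1\pi_*$ vanishes on line bundles, where $\pi:\bar Z\to\Spec P$ is the projection.

The fiber of $\pi$ over a noncentral $\rho$ has at most one point. Over a central $\rho$ it is a section of $\bar Z\to\bP^2$, with normal bundle $\mathrm{Hom}(H_1(M),\bC\xi)=\cO(-1)^t$. The restriction of a line bundle to any infinitesimal neighborhood of this section is filtered by line bundles on $\bP^2$, and these have no $H^1$. The theorem on formal functions finishes the proof.
\end{proof}

\begin{prop}\label{vanish}
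If every component of $X(M)$ through $\chi$ has dimension at most $e$, then the localization of $\cT$ at $\chi$ is zero.
\end{prop}

\begin{proof}
{\em Case 1.} Here $J_0=0$ and $\cT=H_1(\cK^G)$. By (\ref{count}), (\ref{spin}) and Lemma \ref{depth}, we have $H^j_\fa(\cK_n^G)=0$ for all $n$ and all $j<N$. Since $\cK_{1+j}=0$ for $j\ge N$, (\ref{acyc}) applies.

{\em Case 2.} Cover $\fg\setminus0$ by its three coordinate charts. The \v Cech complex of $S$ has cohomology $S$ in degree zero and $S'=\bigoplus_{j\le-3}S_j'$ in degree two, where $S'_{-3-j}$ is dual to $S_j$. Tensor it over $S$ with $\cE$, count \v Cech degree negatively, and let $\mathbb H$ be the homology of the total complex. Taking \v Cech cohomology first gives an equivariant exact sequence
\[\mathbb H_5\to H_7(\cK\otimes S')\to H_4(\cE).\]
In degrees $8$, $7$ and $6$ the complex $\cK\otimes S'$ is
\[\cK_2\oplus(\cK_0\otimes\fg)\xrightarrow{(\partial,\delta)}\cK_1\xrightarrow{\partial}\cK_0.\]
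So the middle term of the sequence is $(J_1\cap J_2)/(J_1J_2+J_0)$, whose invariant part is $\cT$. Taking $D$-homology first shows that $\mathbb H_5$ is built from $H^0$ and $H^2$ of the odd part of $\cH$ and from $H^1$ of the even part. By Lemma \ref{sheaf}, $\mathbb H_5=0$.

It remains to show that $H_4(\cE^G)=0$. The filtration by powers of $\xi$ is finite in each degree, so each homology group of $\cE$ is killed by a power of $\fa$. Given $j\ge0$, write $4+j=N-s$. By (\ref{spin}), the module $\cE_{4+j}=\bigoplus_i\cK_{N-s+2i}\otimes S_i$ has the form $P\otimes U$ with $U$ of spin at most $s$, and it is zero if $s<0$. If $0\le s\le g-2$ then $j\le3g-4-e$. If $s\ge g-1$ then $j\le2g-3-e$. Either way Lemma \ref{depth} gives $H^j_\fa(\cE^G_{4+j})=0$, and (\ref{acyc}) applies.
\end{proof}

We can now extend Theorem \ref{BPS} to all orders.

\begin{theorem}\label{main}
Let $M$ be a compact orientable 3-manifold with $\dim X(M)\le e(M)$.
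\begin{enumerate}
\item $\Phi$ lifts to an isomorphism of $\bC[[h]]$-modules $\widehat K(M)\to\cC(M)[[h]]$.
\item Links whose images in $\cC(M)$ are linearly independent over $\bC$ are linearly independent in $K(M)$ over $R$.
\item If $\partial M$ contains no torus, then $K(M)$ has no $(A+1)$-torsion.
\end{enumerate}
Conversely, if a closed manifold $M$ satisfies any one of these conclusions, then $X(M)$ is finite.
\end{theorem}

\begin{proof}
Proposition \ref{vanish} gives $\cT=0$. By Proposition \ref{divide}, the quotient $K'=\cA/(I_1'+I_2)$ of $K(M)$ has no $h$-torsion. By Lemma \ref{sat} it agrees with $K(M)$ modulo every power of $h$, and it equals $K(M)$ if $t=0$. This proves (3). Parts (1) and (2) follow from Theorem \ref{BPS} and the remark on modules without $h$-torsion in Section 2.

For the converse (compare \cite[Theorem 2.1]{BD1}), that remark shows that each of (1) and (3) implies (2). Then Theorem \ref{finite} gives $\dim\cC(M)\le\rk K(M)<\infty$.
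\end{proof}

The hypothesis holds for every closed manifold without essential surfaces \cite{CS}, and for every knot exterior without closed essential surfaces \cite{CCGLS}. The skein modules of such manifolds are conjectured to be torsion free \cite[Conjecture 1.1]{BD1}. Part (3) confirms this at $A=-1$ in the closed case. We make no claim about torsion at other values of $A$, or about the converse when $\partial M\neq\emptyset$.

When $X(M)$ is infinite, its isolated points still deform.

\begin{theorem}\label{rank}{\rm (Compare \cite[Theorem 1.1]{DKS} and \cite{FFK}).}
For every closed orientable 3-manifold,
\[\rk K(M)\ge\sum_{\chi\text{ isolated in }X(M)}\dim_\bC\cC(M)_\chi.\]
In particular, if $X(M)$ is finite then $\rk K(M)\ge\dim V(M)$.
\end{theorem}

\begin{proof}
The product $\cC_0$ of these local rings is a direct factor of $\cC(M)$, and $\cC_0\cT=0$ by Proposition \ref{vanish}. By Proposition \ref{divide}(2), lifts of a basis of $\cC_0$ are independent in $K(M)$.
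\end{proof}

For tame $K(M)$ the upper bound of \cite{DKS} turns this into the equality $\rk K(M)=\dim V(M)$. We do not know whether equality holds for every small manifold.

\section{The Generic Module}

If $b_1(M)>0$ there may be no isolated characters, and Theorem \ref{rank} then says nothing. We show that the rank is positive regardless. Following Gilmer and Masbaum \cite{GM}, we look for a single skein whose quantum invariants are nonzero at infinitely many roots of unity. The notation of Sections 3 and 4 is no longer in force.

Let $M$ be obtained by surgery on a framed link $L\subset S^3$ with $l\ge1$ components. Define $p_n\in\bZ[z]$ for $n\in\bZ$ by $p_0=0$, $p_1=1$ and $p_{n+1}+p_{n-1}=-zp_n$. For $n\in\bZ^l$, let $J(n)\in\bZ[A^{\pm1}]$ be the Kauffman bracket of $L$ with its $i$-th component cabled by $p_{n_i}$. The function $J$ is odd in each variable, and at $A=-1$ it equals $n_1\cdots n_l$. For $u,v\in\bZ^l$ define operators
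\[(Q^uf)(n)=A^{2u\cdot n}f(n),\qquad(E^vf)(n)=f(n+v).\]
The monomials $E^vQ^u$ span an algebra $\bT$ over $\bQ(A)$, the quantum torus on $l$ pairs of generators. Call $|u|+|v|$ the length of a monomial, using the Euclidean norm. The {\em growth} of a vector in a module is the dimension of the span of its images under the monomials of length at most $k$, as a function of $k$.

\begin{theorem}\label{holo}\mbox{}
\begin{enumerate}
\item {\rm (Garoufalidis--L\^e \cite{GL1,GL2})} $J$ is $q$-holonomic; that is, it has growth $O(k^l)$.
\item {\rm (Bernstein's inequality \cite{MP,Sa})} Over any field containing $\bQ(A)$, no nonzero vector in a module over the quantum torus on $m$ pairs of generators has growth $O(k^{m-1})$.
\end{enumerate}
\end{theorem}

Part (1) is proved in \cite{GL1} for positive colors. It passes to $\bZ^l$ because extension by zero, reflections and sums preserve $q$-holonomicity \cite{GL2}. The next lemma is a form of the Bernstein polynomial for $q$-difference equations.

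\begin{lemma}\label{bfun}{\rm (Compare \cite{Sa}).}
For each unit vector $w\in\bR^l$ there is an operator
\[b(A,E^v)+\sum_{u\cdot w<0}b_u(A,E)Q^u\]
annihilating $J$, in which $v\cdot w\ne0$, the sum is finite, $b$ and the $b_u$ are Laurent polynomials over $\bZ$, and $b\ne0$.
\end{lemma}

\begin{proof}
Give $E^vQ^u$ the degree $u\cdot w$. Let $\Lambda=\{u\in\bZ^l\mid u\cdot w=0\}$ have rank $m$, and choose a complement $\Lambda'$. Let $\bT_0$ be the part of $\bT$ of degree zero. Consider the annihilators of $J$ with no terms of positive degree. Their parts of degree zero form a left ideal $\mathfrak l\subset\bT_0$.

If monomials $D_j\in\bT_0$ are independent modulo $\mathfrak l$, then the functions $Q^uD_jJ$ with $u\in\Lambda'$ are independent. To see this, take the unique $u$ of greatest degree in a relation and multiply by $Q^{-u}$. It follows from Theorem \ref{holo}(1) that $1\in\bT_0/\mathfrak l$ has growth $O(k^m)$.

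The orthogonal complement of $\Lambda$ is rational and contains $w$, so it contains some $v\in\bZ^l$ with $v\cdot w\ne0$. The element $X=E^v$ is central in $\bT_0$. Extend scalars in $\bT_0/\mathfrak l$ from $\bQ(A)[X]$ to $\bQ(A,X)$. Elements independent over this field, multiplied by $1,X,\dots,X^k$, are independent over $\bQ(A)$. So the image of $1$ has growth $O(k^{m-1})$ over $\bQ(A,X)$. A basis of $\Lambda$ and a set of dual vectors give a quantum torus on $m$ pairs inside $\bT_0$. By Theorem \ref{holo}(2) the image of $1$ is zero, which means that $\mathfrak l$ contains a nonzero polynomial in $X$. Now clear denominators.
\end{proof}

For an odd prime $r$ let $\zeta=-\exp(\pi i/2r)$, a primitive $4r$-th root of unity. Let $J_r$ be the value of $J$ at $A=\zeta$, and let $[n]=(\zeta^{2n}-\zeta^{-2n})/(\zeta^2-\zeta^{-2})$. We recall three standard facts \cite[Chapters 13 and 14]{Li}. First, a component cabled by a multiple of $p_r$ makes the bracket vanish, so $J_r$ has period $2r$ in each variable. Second, cabling $L$ by $\sum_{n=1}^{r-1}[n]p_n$ and taking the bracket defines a linear map $\tau_r:K(M)\to\bC$ with $\tau_r(Ax)=\zeta\tau_r(x)$. Third, for $0<n<r$, a meridian cabled by $p_c$ about a component cabled by $p_n$ multiplies the bracket by $[nc]/[n]$.

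For $c\in\bZ^l$ let $x_c\in K(M)$ consist of the meridians of $L$, cabled by the $p_{c_i}$. These facts give
\begin{equation}\label{fourier}
(\zeta^2-\zeta^{-2})^l\,\tau_r(x_c)=\sum_{n\in(\bZ/2r)^l}J_r(n)\zeta^{2n\cdot c}=:F_r(c).
\end{equation}

The next proof uses a covering argument of Bieri and Strebel \cite{BS}. Reduction of large colors by recurrences is also the method of \cite{BD2}.

\begin{lemma}\label{spread}
There are constants $c_0$ and $\epsilon\in(0,1)$, independent of $r$, such that if $F_r(c)=0$ for all $|c|\le c_0$ then $F_r(c)=0$ for all $|c|\le\epsilon r$.
\end{lemma}

\begin{proof}
The inequalities in Lemma \ref{bfun} are open conditions on $w$. By compactness there are finitely many such operators, and an $\eta>0$, such that for each unit vector $w$ one of them has $|v\cdot w|>\eta$ and has $u\cdot w<-\eta$ for every $u$ in its sum. Given $c\ne0$, take the operator for $w=c/|c|$. The Fourier transform of the resulting recurrence is
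\[b(\zeta,\zeta^{-2v\cdot c})F_r(c)=-\sum_ub_u(\zeta,\zeta^{-2c})F_r(c+u).\]
Choose $c_0$ so large that, for $|c|>c_0$, we have $|c+u|<|c|$ for all these $u$ and $b(A,A^{-2v\cdot c})\neq0$ in $\bZ[A^{\pm1}]$. The breadth of this Laurent polynomial is at most a constant times $|c|$, while $\zeta$ has degree $2r-2$ over $\bQ$. So, for a suitable $\epsilon$, it is nonzero at $\zeta$ whenever $c_0<|c|\le\epsilon r$. Induct on $|c|^2$.
\end{proof}

\begin{lemma}\label{low}
Let $0<\epsilon<1$. For all large $r$ there is a $c$ with $|c|\le\epsilon r$ and $F_r(c)\ne0$.
\end{lemma}

\begin{proof}
Present $L$ as a closed braid in which the $i$-th component has $s_i$ strands. We claim that
\begin{equation}\label{bound}
|J_r(n)|\le\prod_i|n_i|^{s_i}\qquad\text{for all $r$ and $n$.}
\end{equation}
By periodicity and oddness we may assume $0<n_i<r$. Up to a factor of modulus one, $J_r(n)$ is the bracket of the closure of $\beta f$, where $\beta$ is the cabled braid and $f$ is a tensor product of Jones--Wenzl idempotents. In the Temperley--Lieb algebra at $\zeta$, with its standard involution, $\beta$ is unitary and $f$ is self-adjoint. The loop value has square $4\cos^2(\pi/r)$, so the normalized Markov trace is positive semidefinite \cite{J}. The Cauchy--Schwarz inequality gives $|\tr(\beta f)|\le\tr(f)$. The closure of $f$ has bracket $\pm\prod[n_i]^{s_i}$, and (\ref{bound}) follows.

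Choose a smooth function $\varphi$ on $\bR^l$ that is supported in $|x|<\epsilon$ and equals $x_1\cdots x_l$ near the origin. Extend it with period $2$ in each variable and write $\varphi(x)=\sum_n\lambda_n\exp(-\pi i\,n\cdot x)$. By Fourier inversion,
\[(2r)^{-l}\sum_{c\in(\bZ/2r)^l}\varphi(c/r)F_r(c)=\sum_{n\in\bZ^l}\lambda_nJ_r(n).\]
As $r\to\infty$ we have $\zeta\to-1$, so $J_r(n)\to n_1\cdots n_l$. The $\lambda_n$ decay faster than any power of $|n|$. By (\ref{bound}) and dominated convergence, the right side tends to
\[\sum_n\lambda_nn_1\cdots n_l=(-\pi i)^{-l}\,\partial_1\cdots\partial_l\varphi(0)\ne0.\qedhere\]
\end{proof}

\begin{theorem}\label{nonzero}
For every compact orientable 3-manifold $M$ we have $\rk K(M)\ge1$.
\end{theorem}

\begin{proof}
Filling the boundary with handlebodies induces a surjection of skein modules, so we may assume $M$ is closed. By Lemmas \ref{spread} and \ref{low}, for every large prime $r$ there is a $c$ with $|c|\le c_0$ and $F_r(c)\ne0$. One such $c$ serves for infinitely many $r$. If $f(A)x_c=0$ with $f\in R$, then (\ref{fourier}) shows that $f$ vanishes at infinitely many roots of unity, and so $f=0$. Thus $x_c$ is not a torsion element.
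\end{proof}

\end{document}
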